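\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem 5.1}
\newtheorem*{thmB}{Theorem 5.2}
\newtheorem*{thmC}{Theorem 5.3}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}\quad}

\begin{document}
\title{Stein fillings and taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sutured manifold $M$ with annular sutures is taut exactly when $M\times I$ has a Stein structure adapted to the sutures. We prove this, and deduce that every closed irreducible 3--manifold with nonzero Thurston norm is Stein fillable. We also show that a positive first Betti number does not suffice, even for strong fillability.
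\end{abstract}
\maketitle

\section{Introduction}

Our purpose is to replace tightness by Stein fillability in the correspondence between taut foliations and contact structures. Gabai \cite{Ga1} constructed taut foliations on taut sutured manifolds and on closed irreducible 3--manifolds with $b_1>0$. Eliashberg and Thurston \cite{ET} perturbed taut foliations to weakly fillable contact structures (see \cite{Bo2,KR} for foliations of low regularity). Honda, Kazez and Mati\'c \cite{HKM} found a converse for manifolds with boundary: an irreducible sutured manifold with annular sutures is taut if and only if it carries a tight contact structure. It has since been shown that this contact structure can be chosen hypertight \cite{CH}, or with nonzero invariant in sutured Floer homology \cite{HKM2}.

Much less is known about stronger kinds of filling. A foliation of a closed manifold $Y$ with no invariant transverse measure gives a Liouville structure on $Y\times I$ (see Massoni \cite{Ma}), but a connected domain with disconnected boundary is never Stein. Perturbations of taut foliations need not be strongly fillable \cite{El}, and strongly fillable ones need not be Stein fillable \cite{Gh,Bo1}. Whether a given manifold has \emph{some} Stein filling has been decided for special families, such as Seifert fibered spaces \cite{Go,LL}. To our knowledge weak fillability was the best filling result for general irreducible, or even hyperbolic, manifolds with $b_1>0$.

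Our basic tool is Avdek's Liouville connect sum \cite{Av}, which generalizes cobordisms of Baker--Etnyre--Van Horn-Morris and of Baldwin. In Section \ref{ribbons} we combine it with an observation of Baldwin and Sivek \cite{BS} to exchange one piece of a Stein fillable manifold for another, at the cost of some twisting. In Section \ref{thick} we show that the Liouville connect sum reverses a sutured manifold decomposition. This leads to \emph{Stein thickenings}, which are Stein structures on $M\times I$ for which $\bdry M$ is a convex surface divided by the sutures. Section \ref{fol} supplies a class of foliations that absorbs the twisting. Our first result strengthens the main theorem of \cite{HKM}; note that condition (3) detects irreducibility.

\begin{thmA}
Let $(M,\gamma)$ be a sutured manifold with annular sutures $\Gamma=s(\gamma)$, not assumed irreducible. The following conditions are equivalent.
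\begin{enumerate}
\item $(M,\gamma)$ is taut.
\item $(M,\gamma)$ carries a taut foliation.
\item $(M,\Gamma)$ has a Stein thickening.
\item $M$ is irreducible and $(M,\Gamma)$ carries a tight contact structure.
\end{enumerate}
The contact structure induced on $M$ by any Stein thickening is universally tight.
\end{thmA}

The main result is a counterpart for closed manifolds.

\begin{thmB}
Let $Y$ be a closed oriented irreducible 3--manifold and $\Sigma\subset Y$ a connected norm-minimizing surface of genus at least two. Then $Y$ carries a Stein fillable contact structure $\xi$ with $\langle e(\xi),[\Sigma]\rangle=\chi(\Sigma)$. In particular, a closed oriented irreducible 3--manifold whose Thurston norm is not identically zero is Stein fillable.
\end{thmB}

This applies, with either orientation, to every closed orientable hyperbolic 3--manifold with $b_1>0$. By Gabai \cite{Ga2} it also applies to $0$--surgery on every knot of genus at least two in $S^3$. One would like to have the theorem under Gabai's hypothesis $b_1>0$ alone. That statement is false.

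\begin{thmC}
There are infinitely many closed oriented irreducible 3--manifolds with $b_1=2$ which carry no strongly fillable contact structure.
\end{thmC}

These manifolds carry taut foliations, and hence weakly fillable contact structures.

\section{Ribbons and Stein fillings}\label{ribbons}

Manifolds are oriented, and contact structures are positive and cooriented. We follow \cite{HKM} for sutured manifolds and convex splittings. Thus \emph{annular sutures} means that $M$ has no closed component, $\gamma$ consists of annuli, and every component of $\bdry M$ contains a suture. We use Giroux flexibility, Legendrian realization and edge-rounding as in \cite{HKM,H1}. Two contact manifolds can be glued along convex boundaries by a diffeomorphism matching the dividing sets and signs. The result depends only on the isotopy class of this map of pairs, and on the two contact structures up to deformation with convex boundary. Weinstein cobordisms preserve Stein fillability \cite{CE}.

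A \emph{ribbon} is a compact oriented surface $F$ in a contact manifold on which some contact form restricts to a Liouville form $\beta$, that is, $d\beta>0$ and $\beta>0$ on $\bdry F$. It has a neighborhood $(F\times[-w,w],d\tau+\beta)$, which we call a \emph{product}. After rounding corners, a product has convex boundary divided by $\bdry F$. Cutting along product disks shows that it is the only tight contact structure with this boundary.

More generally, suppose the boundary of a contact manifold consists of ribbons $R_+$ and $R_-$, cooriented outward and inward, joined by annuli near which it looks like a product. Then rounding gives a convex boundary divided by these annuli \cite{CGHH}.

Let $\ell$ be a nonseparating curve in the positive region of a convex surface. By Legendrian realization, cutting along the surface and regluing by a Dehn twist about $\ell$, of the appropriate handedness, is a Legendrian surgery. We call twists of this handedness \emph{positive}.

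\begin{thm}[Avdek \cite{Av}]\label{sum}
Let $Q_1,Q_2$ be disjoint products over $F$ in a closed, possibly disconnected, contact 3--manifold $Y$. Delete their interiors and glue $\bdry Q_1$ to $\bdry Q_2$ by $(x,\tau)\mapsto(x,-\tau)$. There is a Weinstein cobordism from $Y$ to the resulting contact manifold. Smoothly it attaches $Q_1\times[0,1]$ along $Q_1\sqcup Q_2$.
\end{thm}

This is the \emph{Liouville connect sum}. Liouville forms on $F$ make up a convex set, so the two ribbons may be identified by any orientation-preserving diffeomorphism.

\begin{defn}
Let $X$ be a compact contact manifold with no closed components and with convex boundary divided by $\Gamma$. An \emph{auxiliary surface} for $X$ is a compact connected oriented surface $T$ whose boundary consists of a copy of $\Gamma$ and a nonempty \emph{free boundary}. We write $X[T]$ for $X$ with $T\times I$ attached along $\Gamma$.
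\end{defn}

The contact form on $T\times I$ is $d\tau+\beta$, where $d\beta>0$ and the Liouville field enters along $\Gamma$ and exits along the free boundary. Equivalently, $X[T]$ is obtained by attaching contact 1--handles to $X$, one for each band used to build $T$ from $\Gamma\times[0,1]$. Auxiliary surfaces are borrowed from the closures of Kronheimer and Mrowka; see \cite{BS}.

\begin{lemma}\label{kill}
Given $X$, there is $g_0$ such that, whenever $T$ has genus at least $g_0$, Legendrian surgery on some link in the interior of $X[T]$ yields a product.
\end{lemma}

\begin{proof}
By the existence of partial open books \cite{HKM2}, $X$ is obtained from a product by attaching contact 2--handles. Attaching a contact 2--handle, and then a contact 1--handle joining its two faces, is the same as a contact $(+1)$--surgery \cite[Section 4.2.3]{BS}. Such a surgery is cancelled by a Legendrian surgery. Hence there is a surface $T_0$, made from $\Gamma\times[0,1]$ by adding bands, such that Legendrian surgery turns $X\cup(T_0\times I)$ into a product. Every $T$ of large genus is made from $T_0$ by adding more bands, and adding contact 1--handles to a product gives a product.
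\end{proof}

For a surface with boundary, $\delta$ denotes the product of the positive twists about all the boundary components. It is central in the mapping class group.

\begin{lemma}\label{mcg}
Let $F$ be connected, of genus $g\ge2$, with at most $4g+4$ boundary components. For every mapping class $\psi$ of $F$ rel boundary there is $\nu$ such that $\psi\delta^\nu$ is a product of positive twists about nonseparating curves.
\end{lemma}

\begin{proof}
The class $\delta$ is a nonempty product of positive nonseparating twists. For $4g+4$ boundary components this is the monodromy relation of a pencil of curves of bidegree $(2,g+1)$ (see Tanaka \cite{Ta}), and the other cases follow by capping off. So $t_\ell^{-1}\delta$ is such a product for one nonseparating $\ell$, and by conjugation for all. Nonseparating twists generate the mapping class group \cite{FM}.
\end{proof}

\begin{defn}
A \emph{Stein thickening} of $(M,\Gamma)$ is a Stein domain structure on $M\times I$, with corners rounded, such that $\bdry M$ is a convex surface in the boundary $DM=M\cup-M$, with dividing set $\Gamma$ and regions $R_\pm(\Gamma)$.
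\end{defn}

\begin{prop}[Replacement]\label{replace}
Let $X_0$ be a compact contact manifold with convex boundary and no closed components. Let $X$ carry the contact structure induced by a Stein thickening, and fix an orientation-preserving identification $\bdry X=\bdry X_0$ respecting $R_\pm$. Fix $b\ge1$, and let $T$ be an auxiliary surface with $b$ free boundary components and sufficiently large genus. Then there is an integer $\nu$ with the following property.

Let $C\cup X_0[T]$ be a closed contact manifold. If regluing $X_0[T]$ by $\delta^{-\nu}$ along $F=R_+(X_0[T])$ gives a Stein fillable manifold, then $C\cup X[T]$ is Stein fillable.
\end{prop}

\begin{proof}
Write $DX=X\cup X^*$. A Weinstein 1--handle attached at two points of the dividing set of $\bdry X$ adds a contact 1--handle to each side. So $X[T]\cup X^*[T]$ is Stein fillable. Take the genus of $T$ so large that Lemma \ref{kill} applies to $X_0$ and $X^*$, and Lemma \ref{mcg} applies to the connected surface $F$.

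Use Legendrian surgery to turn $X_0[T]$ and $X^*[T]$ into products, and form the Liouville connect sum along these products. The effect is to remove $X_0[T]$ and insert $X[T]$. We may identify the products so that the gluing is the prescribed one on $R_-$. On $R_+$ it then differs from the prescribed one by a mapping class $\psi$ of $F$. The class $\psi$ depends neither on $C$ nor on how $X_0[T]$ is attached to $C$.

Choose $\nu$ so that $\psi^{-1}\delta^\nu$ is a product of positive nonseparating twists. Starting from the reglued manifold, the operations above give a Stein filling of $C\cup X[T]$ reglued by $\psi\delta^{-\nu}$. Further Legendrian surgeries correct the gluing.
\end{proof}

\section{Convex decompositions and Stein thickenings}\label{thick}

Call a decomposing surface \emph{good} if it has no closed component and each of its boundary components crosses the sutures. We use Gabai's hierarchies in the form given in \cite[Lemma 4.5 and Theorem 8.2]{Ju}.

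\begin{thm}[Gabai \cite{Ga1}]\label{hier}
A taut sutured manifold with annular sutures can be decomposed into a product sutured manifold along a finite sequence of good surfaces.
\end{thm}

Decomposition along a good surface $S$ is the convex splitting along $(S,\sigma)$, where $\sigma$ consists of arcs cutting off disjoint negative half-disks \cite[Section 5]{HKM}.

\begin{prop}\label{glue}
Let $(M,\Gamma)\stackrel{S}{\rightsquigarrow}(M',\Gamma')$ be a decomposition along a good surface. If $(M',\Gamma')$ has a Stein thickening, then so does $(M,\Gamma)$.
\end{prop}

\begin{proof}
The convex surface $\bdry M'\subset DM'$ contains two copies $S_\pm$ of $S$, each meeting $\Gamma'$ in $\sigma$. The rest of $(\bdry M',\Gamma')$ is $(\bdry M,\Gamma)$ cut along $\bdry S$. Since $S$ is good, we can make $\bdry S_\pm$ Legendrian. In an invariant neighborhood $\bdry M'\times[-1,1]$, let $Q_\pm$ be $S_\pm\times[-1,1]$ with its edges rounded. Its boundary is convex and meets $\bdry M'$ in the Legendrian \emph{equator} $\bdry S_\pm$.

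By the edge-rounding rule, the arcs of $\sigma$ on the two faces of $Q_\pm$ join alternately. They form one curve zigzagging along each component of the equator. As $Q_\pm$ is tight, it is a product over $S$. The half of $\bdry Q_+$ lying in $M'$ is negative apart from half-disks, and the half of $\bdry Q_-$ lying in $M'$ is positive apart from half-disks.

Map $\bdry Q_+$ to $\bdry Q_-$ by the identity of $S$ on the halves in $M'$, and also on the halves in $-M'$. After a rotation near the equator, this map carries zigzags to zigzags and is the gluing map of Theorem \ref{sum}. By Giroux flexibility we may glue so that the Legendrian equators are identified. The cobordism attaches $S\times I\times[0,1]$ to $M'\times I$ along $S_\pm\times I$. The result is a Stein structure on $M\times I$.

In its boundary, the convex surface $\bdry M'\setminus(S_+\cup S_-)$ closes up along the equator to a convex copy of $\bdry M$. On the equator, the endpoints of its dividing arcs alternate with the points of the zigzag. On each component we are free to change the rotation by any number of periods of the zigzag. This realizes every cyclic matching of the endpoints that respects signs. We choose the matching which gives $\Gamma$.
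\end{proof}

\section{Foliations of surface bundles}\label{fol}

Let $\mathcal F=\ker\alpha_0$ be a smooth foliation of a closed 3--manifold. For a 1--form $\eta$ put
\[
D\eta=\alpha_0\wedge d\eta+\eta\wedge d\alpha_0 .
\]
If $D\eta>0$, then $\alpha_0+\eps\eta$ is a contact form for small $\eps>0$, and $\eta$ is called a \emph{linear deformation} \cite{ET}. These forms make up a convex set, and the condition is open in $\alpha_0$. So by Gray's theorem they define an isotopy class $\xi(\mathcal F)$, which is constant along smooth paths of foliations admitting linear deformations.

Adding a function times $\alpha_0$ to $\eta$ does not change $D\eta$. Multiplying both $\alpha_0$ and $\eta$ by a positive function $\lambda$ multiplies $D\eta$ by $\lambda^2$. Where $d\alpha_0=0$, the condition $D\eta>0$ says that $d\eta>0$ on the leaves.

\begin{thm}[Eliashberg--Thurston {\cite[Theorem 2.1.2]{ET}}]\label{lin}
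A smooth foliation with no compact leaf, and with nontrivial linear holonomy along some curve, has a linear deformation.
\end{thm}

Let $\Sigma$ be a closed connected surface of genus $g\ge2$. Call two nonseparating curves \emph{adjacent} if they are disjoint and their union does not separate. Up to isotopy, any two nonseparating curves are joined by a chain of adjacent ones. Indeed, there is a chain of consecutively disjoint ones \cite{FM}, and a bounding pair has a common adjacent curve.

Take finitely many cooriented nonseparating curves $c_j$, with annular neighborhoods $A_j$ and dual closed 1--forms $\omega_j$ supported in $\operatorname{int}A_j$. On $\Sigma\times(\R/L\Z)$ consider
\[
\alpha_0=dt-\sum_j f_j(t)\,\omega_j .
\]
Say that $j$ is \emph{active} at height $t$ if $f_j(t)\ne0$.

\begin{defn}
The form $\alpha_0$ defines a \emph{staircase foliation} if:
\begin{enumerate}
\item at each height one or two indices are active, and if two are, their annuli are disjoint and their curves adjacent;
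\item every $f_j$ vanishes somewhere, and some $f_j$ has a simple zero;
\item on some interval only one index is active.
\end{enumerate}
We also allow cutting along finitely many levels $\Sigma\times\{t\}$ and regluing by diffeomorphisms supported away from the annuli active near those levels.
\end{defn}

Condition (1) gives integrability. The \emph{sheet} at height $t$ is the complement in $\Sigma\times\{t\}$ of the open active annuli. It is connected and lies in a leaf. Crossing an active $A_j$ inside a leaf takes height $t$ to $h_j(t)$, where $h_j$ is the time-one map of $f_j\bdry_t$. Every leaf thus contains infinitely many sheets, and is noncompact.

At a simple zero $t_0$ of $f_j$, a curve in $\Sigma\times\{t_0\}$ which crosses $A_j$ once and misses the active annulus has nontrivial linear holonomy. So $\xi(\mathcal F)$ is defined by Theorem \ref{lin}. If $f_j=t-t_0$ near $t_0$, we call such a curve a \emph{sink}. The next lemma is a relative version of the argument of \cite{ET}.

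\begin{lemma}\label{extend}
Let $K$ be a compact set disjoint from a finite collection of sinks. Suppose that each point outside $K$ can be joined to points arbitrarily near a sink by paths in its leaf that miss $K$. If $D\eta_1>0$ on $K$, then some linear deformation agrees with $\eta_1$ near $K$.
\end{lemma}

\begin{proof}
Near a sink there are coordinates $x\in S^1$, $y$, $z$ in which $\alpha_0=dz-z\,dx$ after rescaling. For a nonincreasing bump function $\rho$,
\[
D\bigl(\rho(y^2+z^2)\,dy\bigr)=(2z^2\rho'-\rho)\,dx\wedge dy\wedge dz .
\]
Choosing signs and summing, we get $\zeta$ supported off $K$ with $D\zeta\ge0$, and with $D\zeta>0$ on a neighborhood $U$ of the sinks.

Given $p\notin K$, join $p$ to $U$ by an embedded arc in its leaf missing $K$. In a thin foliated box along the arc, rescale so that $\alpha_0=dz$, with the arc on the $x$--axis. Then $D(u(x)v(y,z)\,dy)=u'v\,dx\wedge dy\wedge dz$. Choose bump functions $u,v$ so that this is positive at $p$, and negative only within a compact subset of $U$. Adding a large multiple of $\zeta$ gives $\zeta_p$, supported off $K$, with $D\zeta_p\ge0$ and $D\zeta_p>0$ at $p$. The set $\{D\eta_1\le0\}$ is compact and misses $K$. So it suffices to add to $\eta_1$ large multiples of finitely many $\zeta_p$.
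\end{proof}

\begin{thm}[Giroux, Gompf, Honda]\label{horiz}
A contact structure on $\Sigma\times S^1$ transverse to the circle fibers is Stein fillable.
\end{thm}

Indeed, such a structure is tight with negative twisting number \cite[Proposition 2.4]{Gi}. There are $2g-1$ tight structures with negative twisting number \cite[Theorem 2.11]{H2}, and they are the boundaries of Gompf's $2g-1$ Stein structures on $\Sigma\times D^2$ \cite{Go}.

\begin{prop}\label{stair}
If $\mathcal F$ is a staircase foliation, then $\xi(\mathcal F)$ is Stein fillable.
\end{prop}

\begin{proof}
Let $J$ be an interval containing no regluing level, on which only one curve $c$ is active. Let $c'$ be adjacent to $c$. Gradually turn on a term for $c'$ over a subinterval of $J$, and then gradually turn off the term for $c$ over a smaller subinterval. This is a path of staircase foliations, and at its end only $c'$ is active on the smaller subinterval. The process can be repeated along any chain of adjacent curves.

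By Lemma \ref{mcg} for the closed surface, the monodromy of the bundle can be cancelled by inserting, within $J$, negative twists about nonseparating curves $\ell_1,\dots,\ell_k$ in order. Deform as above so that there are consecutive disjoint intervals $I_i\subset J$ on which the only active curve is adjacent to $\ell_i$. Then $\alpha_0=dt$ on $H_i\times I_i$, where $H_i$ is a once-punctured torus containing $\ell_i$.

Let $\eta$ be a linear deformation with $\eta(\bdry_t)=0$. Its integral over $\bdry H_i\times\{t\}$ is positive. We can therefore change it inside $H_i$, keeping $d\eta>0$ on leaves, to a fixed small Liouville form on a slightly smaller copy of $H_i$. A convex combination in $t$ cuts off this change. So $\xi(\mathcal F)$ contains products over the $H_i$, foliated by the leaves.

Reglue along the top of each product by the negative twist about $\ell_i$. This gives a staircase foliation $\mathcal F'$. Interpolating linearly across each product, between the Liouville form and its pullback, gives a linear deformation of $\mathcal F'$. For small $\eps$ this only deforms the contact structure on each product, keeping the boundary convex. Hence $\xi(\mathcal F')$ is $\xi(\mathcal F)$ reglued by the twists, and $\xi(\mathcal F)$ is a Legendrian surgery on $\xi(\mathcal F')$.

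The new bundle is trivial, so it has a circle fibration transverse to the levels. Multiplying all the $f_j$ by a constant decreasing towards zero deforms $\mathcal F'$ until it is transverse to these circles. Now apply Theorem \ref{horiz}.
\end{proof}

\section{Main Theorems}

\begin{thm}\label{A}
Let $(M,\gamma)$ be a sutured manifold with annular sutures $\Gamma=s(\gamma)$, not assumed irreducible. The following conditions are equivalent.
\begin{enumerate}
\item $(M,\gamma)$ is taut.
\item $(M,\gamma)$ carries a taut foliation.
\item $(M,\Gamma)$ has a Stein thickening.
\item $M$ is irreducible and $(M,\Gamma)$ carries a tight contact structure.
\end{enumerate}
The contact structure induced on $M$ by any Stein thickening is universally tight.
\end{thm}

\begin{proof}
We may take $M$ connected. The equivalence (1)$\Leftrightarrow$(2) is due to Gabai and Thurston (see \cite[Section 5]{HKM}), and (4)$\Rightarrow$(1) is part of \cite[Theorem 6.1]{HKM}.

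(1)$\Rightarrow$(3). A product $F\times I$ has the Stein thickening $F\times D^2$. Apply Theorem \ref{hier} and Proposition \ref{glue}.

(3)$\Rightarrow$(4). For every finite cover $\widetilde M$ of $M$, the domain $\widetilde M\times I$ is Stein, so $\widetilde M$ is tight. Fundamental groups of compact 3--manifolds are residually finite (Hempel, Perelman). An overtwisted disk in the universal cover would therefore embed in a finite cover. Thus $M$ is universally tight.

A Stein surface contains no homologically nontrivial embedded sphere of square zero \cite{LM}. So every embedded sphere in every $\widetilde M$ is null-homologous. If $M$ were reducible, it would follow that $M=M_1\#Y_1$ with $Y_1\neq S^3$ closed. By the Poincar\'e conjecture and residual finiteness, $Y_1$ has a connected cover of finite degree at least two. The induced cover of $M$ has several summands $M_1$, and a sphere separating their boundaries is not null-homologous. This is a contradiction.
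\end{proof}

The remaining two theorems are proved in the next two subsections.

\begin{thm}\label{B}
Let $Y$ be a closed oriented irreducible 3--manifold and $\Sigma\subset Y$ a connected norm-minimizing surface of genus at least two. Then $Y$ carries a Stein fillable contact structure $\xi$ with $\langle e(\xi),[\Sigma]\rangle=\chi(\Sigma)$. In particular, a closed oriented irreducible 3--manifold whose Thurston norm is not identically zero is Stein fillable.
\end{thm}

\begin{thm}\label{C}
There are infinitely many closed oriented irreducible 3--manifolds with $b_1=2$ which carry no strongly fillable contact structure.
\end{thm}

\subsection{Proof of Theorem \ref{B}}

The last assertion follows from the first, applied to a component of negative Euler characteristic of a norm-minimizing surface. To prove the first, we write $Y=E\cup X$, where $X$ is taut with annular sutures. We build a model $Y_0=E\cup X_0$ from a staircase foliation, find a large auxiliary surface in one of its leaves, and replace $X_0$ by $X$.

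\step1 We first decompose $Y$. Cutting along $\Sigma$ gives a taut sutured manifold $M$ with $R_\pm\cong\Sigma$. The image of $H^1(M;\mathbb Q)$ in $H^1(R_+;\mathbb Q)\oplus H^1(R_-;\mathbb Q)$ is Lagrangian, so it lies in neither summand. Hence some class in $H_2(M,\bdry M)$ has nonzero boundary on both $R_+$ and $R_-$.

By \cite[II, Lemma 0.7]{Ga2}, this class is represented by a groomed surface $S$ giving a taut decomposition. This means that $S\cap R_\pm$ consists of $k_\pm\ge1$ coherently oriented parallel copies of a nonseparating curve $c_\pm$. No component of $S$ is a disk, as $\Sigma$ is incompressible. We discard the closed components of $S$. The decomposition remains taut, because its result decomposes further to a taut sutured manifold \cite[II, Lemma 0.4]{Ga2}.

Let $X$ be the result of this decomposition. It is the complement of a regular neighborhood $E$ of $\Sigma\cup S$, and it has annular sutures. Fix a Stein thickening of $X$, using Theorem \ref{A}.

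\step2 Next we define a staircase foliation $\mathcal F$ of $\Sigma\times S^1$. Choose a cyclic chain of adjacent curves $c_0,\dots,c_{r-1}$ with $c_0=c_+$ and $c_m=c_-$, where $2\le m\le r-2$. Put $k_0=k_+$, $k_m=k_-$, and $k_j=1$ otherwise. Let $k=\max k_j$.

Cover the circle by intervals $J_j$ with integer endpoints, in cyclic order. Consecutive ones overlap in an interval of length $k$, and the others are disjoint. All have length $20k$, except that $J_1$ may be longer. Let $0$ and $d>0$ be the midpoints of $J_0$ and $J_m$. Let $f_j$ equal $k_j$ on the $\frac14$--neighborhood of $J_j$, be positive on the open $\frac12$--neighborhood, and vanish elsewhere.

Put $w=\frac18$. For integers $n$, call $[n-w,n+w]$ a \emph{step} and $(n+w,n+1-w)$ a \emph{gap}. Within $J_j$, the map $h_j^{\pm1}$ translates steps to steps and gaps to gaps. A step that translation would take out of $J_j$ is instead sent into the gap just beyond the end of $J_j$.

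Now consider each gap at distance at least $2k$ from $0$, from $d$ and from the overlaps. It lies in a single $J_j$. Add to $\alpha_0$ a term for a curve adjacent to $c_j$. Its coefficient vanishes outside the gap, equals $t-t_0$ near the midpoint $t_0$, and has no other zero in the gap. Each of these gaps contains a sink, which can be approached in a leaf from every sheet of the gap without crossing $A_j$.

\step3 We now prescribe a linear deformation on a compact set $K$. Let $[-2,3]\times S^1$, with positively oriented coordinates $(s,\theta)$, be a collar in $\Sigma\setminus\operatorname{int}A_0$. Here $\{s=-2\}$ is the boundary circle of $A_0$ that a leaf reaches after climbing across $A_0$. We describe the construction near height $0$. Near height $d$ it is the same, with $t$ replaced by $d-t$ and $c_0,k_0$ replaced by $c_m,k_m$.

Let $T$ be the union of the sheets at heights $1,\dots,d-1$ and of the leaf annuli across $A_j$ that join heights $n$ and $n+k_j$ in $J_j\cap[1,d-1]$. From the first $k_0$ sheets delete the part $\{s<2\}$ of the collar, and do likewise for the last $k_m$ sheets.

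The surface $T$ is connected, because $k_1=\dots=k_{m-1}=1$ and the overlaps have length $k$. Its boundary consists of $k_++k_-$ circles $\{s=2\}$ and a free boundary, which lies at heights in the overlaps. The number of free boundary components does not depend on the length of $J_1$, while the genus of $T$ tends to infinity with that length. Vertical translates of $T$ lie in leaves, and form a box $T\times[-w,w]$ on which $\alpha_0=d\tau$.

Let $K$ be the union of this box with the following pieces and their counterparts near height $d$:
\begin{itemize}
\item the solid tori $V_n=\{|s|\le1\}\times[n+w,n+1-w]$, for $0\le n<k_0$;
\item the annuli $\{1\le s\le2\}$ at heights $n+w$ for $1\le n<k_0$, and at heights $n-w$ for $1\le n\le k_0$;
\item the \emph{floor}, the piece of leaf that starts from $\{s=1\}$ at height $w$, runs over the rest of that sheet, climbs across $A_0$, and ends on $\{s=2\}$ at height $k_0+w$.
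\end{itemize}
We call the annuli and the floor \emph{connecting pieces}. We call the vertical annuli $\{s=1\}\subset\bdry V_n$ the \emph{$V$--walls}, and the vertical annuli $\{s=2\}$ of the box the \emph{$T$--walls}.

Each connecting piece joins a $V$--wall to a $T$--wall. The walls and connecting pieces form two closed surfaces, one near height $0$ and one near height $d$. These bound a region $B\cong\Sigma\times I$ containing $T\times[-w,w]$. The solid tori $V_n$ lie outside $B$ and touch it along the $V$--walls. These are $k_+$ annuli parallel to $c_+$ on the bottom of $B$, and $k_-$ annuli parallel to $c_-$ on the top.

Choose a 1--form $\beta$ on $T$ with $d\beta>0$, equal to $s\,d\theta$ near $\{s=2\}$ and positive on the free boundary. Let $\eta_1$ be $\beta$ on the box, and $s\,d\theta$ near the $V_n$ and the $T$--walls. Since $\int s\,d\theta$ is larger at $s=2$ than at $s=1$, the form $\eta_1$ extends over each connecting piece with positive differential. Extend it arbitrarily elsewhere. On $K$ we have $d\alpha_0=0$, so $D\eta_1>0$ there.

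We check the hypothesis of Lemma \ref{extend}. Let $p\notin K$. A leaf annulus across an active annulus either lies in $K$, or has its interior and at least one end outside $K$. So we may assume that $p$ lies on a sheet.

If the height of $p$ is in a step, then $p\notin B$. Apply the appropriate $h_j^{\pm1}$ repeatedly, moving away from $B$. This misses $K$, and at the end of $J_j$ it brings $p$ into a gap.

If the height of $p$ is in a gap, choose $J_j$ containing that gap. Iterating $h_j^{\pm1}$ moves $p$ from gap to gap, and the only possible obstacles are the $V_n$. Every $J_j$ contains $k$ consecutive gaps with sinks, and $J_0$ and $J_m$ contain such gaps on both sides of the $V_n$. So $p$ reaches a gap with a sink, and then approaches the sink.

Lemma \ref{extend} now gives a linear deformation $\eta$ equal to $\eta_1$ near $K$. Put $\alpha=\alpha_0+\eps\eta$.

\step4 In this step we attach $S\times I$ to the $V$--walls. Give $S\times I$ three parallel sutures on each component of $\bdry S\times I$. This sutured manifold is taut. By Theorem \ref{A} its boundary is a convex surface in a Stein fillable manifold $Y'$. The positive region contains a copy of $S$, each of whose boundary circles adjoins a negative annulus.

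By Giroux flexibility, we may take the contact form $\alpha'$ on an invariant neighborhood of this surface to be invariant also under a rotation $\theta$, over each of these annuli and a collar of $\bdry S$. We arrange that $\alpha'(\bdry_\theta)$ vanishes on the core of the annulus and is positive from there through the collar. A slightly shrunken copy of $S$ is a ribbon. It has a product neighborhood $S\times I$ which is $\theta$--invariant near $\bdry S\times I$. Thin annuli about the cores are also ribbons, with $\theta$--invariant product neighborhoods.

In each $V_n$ we have $\alpha=dt+\eps s\,d\theta$, so the annulus $\{|s|\le\frac12\}$ at middle height is a ribbon. Match these annuli with those in $Y'$, according to the way $\bdry S$ lies on $\bdry M$. Form the Liouville connect sum of $(\Sigma\times S^1)\sqcup Y'$ along them, preserving $\theta$, and call the result $Y_0$.

Near each gluing torus the contact structure is $\theta$--invariant, and the two regions where the $\theta$--circles are positively transverse have been joined. In the quotient of this region by rotation, choose a band from $\bdry S\times I$ to the $V$--wall, otherwise disjoint from $S\times I$ and $B$. The band leaves $S$ and enters $B$ in the direction of the Liouville flow. By orientation, it therefore joins top to top and bottom to bottom.

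The union of $B$, $S\times I$ and the preimages of the bands is a copy of $E$. For this, the coorientations that $S$ induces on $c_\pm$ must agree with those in $Y$. We ensure this by the choice of coorientations of $c_0$ and $c_m$ in Step 2.

Let $X_0$ be the closure of $Y_0\setminus E$. Its boundary consists of the $T$--walls and two surfaces $R_\pm(X_0)$. Each of these is a face of $S\times I$, followed by invariant annuli along the bands, followed by connecting pieces. On the invariant annuli the characteristic foliation runs from one end to the other. Rescale the contact form by a small constant on $S$, and by a suitable function along these annuli. This shows that $R_\pm(X_0)$ are ribbons. Thus $X_0$ has convex boundary, divided by the $T$--walls.

Each component of the bottom of $B$ minus the $V$--walls contains exactly one $T$--wall, and an annulus joins that wall to the top of $S\times I$. The symmetric statement holds at the top of $B$. These are precisely the sutures created by decomposing $M$ along $S$. Hence the identification $\bdry X_0=\bdry X$ respects $R_\pm$. Moreover $X_0\cup(T\times[-w,w])=X_0[T]$. Write $Y_0=C\cup X_0[T]$.

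\step5 Finally we replace $X_0$ by $X$. The possible forms $\eta$ make up a convex set, and $\eps$ ranges over an interval. By Gray's theorem, $C$, $X_0$ and $X_0[T]$ do not depend on these choices. The foliation and the prescribed forms outside $B$ do not depend on the length of $J_1$. The same argument, applied outside $B$, shows that the contact manifold $X_0$ does not depend on this length either.

We may therefore take $J_1$ so long that Proposition \ref{replace} applies to $X_0$, $X$ and $T$. Let $\nu$ be the integer it provides.

Represent $\delta^{-\nu}$ by twists in thin collars of the free boundary of $T$, and reglue $\Sigma\times S^1$ along $T\times\{w\}$ by this map. The collars lie in sheets, and miss the annuli active near their heights. So we obtain a staircase foliation $\mathcal F_\nu$ of a surface bundle.

A linear deformation of $\mathcal F_\nu$ is given by $\eta$ outside the box, and inside it by linear interpolation in $\tau$ from $\beta$ to its pullback. For small $\eps$, this changes the contact structure on $X_0[T]$ by a deformation with convex boundary. It follows that $Y_0$, reglued by $\delta^{-\nu}$, is a Liouville connect sum of $\xi(\mathcal F_\nu)$ and $Y'$. It is Stein fillable by Proposition \ref{stair} and Theorem \ref{sum}.

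By Proposition \ref{replace}, $C\cup X[T]=E\cup X=Y$ carries a Stein fillable contact structure $\xi$. On $B$ we have $\xi=\ker\alpha$, which is transverse to $\bdry_t$. So the restriction of $\xi$ to a level $\Sigma\times\{t\}\subset B$ is isomorphic to $T\Sigma$, and $\langle e(\xi),[\Sigma]\rangle=\chi(\Sigma)$. \qed

\subsection{Proof of Theorem \ref{C}}

Let $Z$ be the exterior of the right-handed trefoil, with the usual slopes on $\bdry Z$. It is Seifert fibered over a disk, with singular fibers of orders $2$ and $3$ and regular fibers of slope $6$. The Dehn filling $Z(2)$ has no weakly fillable contact structure \cite{Li,LS}.

Let $H$ be a once-punctured torus. For $m\ge3$ form
\[
Y_m=Z\cup(H\times S^1),
\]
where the $S^1$--fiber has slope $2$ and $\bdry H$ has slope $(2m-1)/m$. Orient $Y_m$ by $Z$. It is irreducible, being a union of irreducible pieces along an incompressible torus. Also $H_1(Y_m)=\Z^2\oplus\Z/(2m-1)$, so these manifolds are distinct.

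We use the results of \cite{H1} on tight solid tori and on $T^2\times I$. In a tight collar of $\bdry Z$, the slopes of convex tori increase cyclically as one moves into $Z$, and all intermediate slopes occur. The first lemma uses the twisting number technique of Etnyre and Honda \cite{EH}.

\begin{lemma}\label{slice}
Every tight contact structure on $Y_m$ contains a basic slice parallel to $\bdry Z$ whose boundary on the side of $H\times S^1$ has slope $2$.
\end{lemma}

\begin{proof}
Make $\bdry Z$ convex. It suffices to find a parallel convex torus in $H\times S^1$ with slope in $[\frac32,2]$, and one in $Z$ with slope outside $[\frac32,2]$. The layer between them then contains the basic slice.

In either piece, consider Legendrian knots isotopic to the regular fiber $h$, with twisting measured against the fibration. If one has twisting $0$, a boundary-parallel convex torus through it has the slope of $h$. This is $2$ or $6$ respectively, as required.

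Otherwise the maximal twisting in that piece is some $-q<0$. Take two disjoint vertical convex tori, each containing a fiber of twisting $-q$, and a convex vertical annulus joining these fibers. By maximality and Legendrian realization, every dividing arc of the annulus crosses it. For the same reason the tori have dividing sets of classes $2(qb_i+p_ih)$, $i=1,2$. Here $b_1,b_2$ and $b=b_1+b_2$ are the boundary classes of a section over the pair of pants determined by the tori and the annulus. Cutting along the annulus and rounding edges gives a convex torus with dividing set of class
\[
2\bigl(qb+(p_1+p_2\pm1)h\bigr).
\]

In $H\times S^1$, take the two sides of an invariant neighborhood of a nonseparating vertical torus. With $b=\bdry H$ we have $p_1+p_2=0$. The resulting slope is $2-q/(qm\pm1)$, which lies in $[\frac32,2]$.

In $Z$, take the boundaries of neighborhoods of the singular fibers. Write $\sigma=p/q$ for the direction of $qb+ph$ or $qb_i+ph$. Orient $h$ so that on $\bdry Z$ the function $\sigma$ increases with the usual slope $r$. If $\sigma_0$ is the direction of the longitude, then
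\[
\sigma-\sigma_0=\frac1{6-r}-\frac16 .
\]
Let $\sigma_1\in\frac12+\Z$ and $\sigma_2\in\pm\frac13+\Z$ be the directions of the two meridians, so that $\sigma_0=\sigma_1+\sigma_2$.

Moving outward from a singular fiber, $\sigma$ decreases from $\sigma_i$. It does not reach the fiber direction, since no fiber has twisting $0$. Hence $e_i=q\sigma_i-p_i$ is positive, with $e_1\in\frac12\Z$ and $e_2\in\frac13\Z$. The new torus has $\sigma-\sigma_0=(\pm1-e_1-e_2)/q$.

If its slope $r$ lay in $[\frac32,2]$, this number would be positive. That forces $e_1=\frac12$ and $e_2=\frac13$, so $q$ is prime to $6$ and $r=6/(q+1)$. But $6/(q+1)\in[\frac32,2]$ only for $q=2,3$.
\end{proof}

\begin{lemma}\label{spine}
After an isotopy, every tight contact structure on $Y_m$ has a contact form $\alpha$ which is $S^1$--invariant on $H\times S^1$, and such that some component $H_0$ of $\{\alpha(\bdry_\theta)\ge0\}\subset H$ misses $\bdry H$. Here $\theta$ is a suitably oriented fiber coordinate.
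\end{lemma}

\begin{proof}
The torus of slope $2$ in Lemma \ref{slice} bounds a copy of $H\times S^1$ whose dividing curves are fibers. A tight contact structure with such a boundary is isotopic to an invariant one \cite{Gi,H2}.

Up to signs, a basic slice has a collar of this torus of the form $\{\kappa\sin x\le y\le2\kappa\}$, with contact form $dx+y\,d\theta$ and $\kappa$ small. Add this collar to $H\times S^1$. Now $\alpha(\bdry_\theta)$ takes both signs, and does not vanish on $\bdry H$. Orient $\theta$ so that it is negative there.
\end{proof}

\noindent\textbf{Completion of the proof of Theorem \ref{C}.}\quad
Suppose that $Y_m$ has a strong filling, and take $\alpha$ and $H_0$ from Lemma \ref{spine}. We remove $H_0\times S^1$ by a symplectic cut. This is a case of the spine removal of Wendl and of Lisi, Van Horn-Morris and Wendl \cite{We,LVW}.

Near each component of $\bdry H_0\times S^1$, rescale so that $\alpha=dx+y\,d\theta$ for $|y|\le\kappa$, with $y>0$ inside $H_0$. Enlarge the filling by a collar $[\rho_0,R]\times Y_m$ with symplectic form $\omega=d(\rho\alpha)$. Over $H$, rotation is a free Hamiltonian action, and up to sign its moment map is $\mu=\rho\,\alpha(\bdry_\theta)$.

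Fix $c$ larger than the values of $\mu$ at $\rho=\rho_0$. Take $R$ so large that, over $H_0$, the set $\{\rho=R,\ \mu\le c\}$ lies in the collars $\{y<\kappa\}$. Over $H_0$, delete $\{\mu>c\}$ and collapse the orbits in $\{\mu=c\}$. This gives a compact symplectic manifold $W$.

In $\bdry W$, each collar has become a solid torus $\{-\kappa\le y\le c/R\}$, on which the kernel of $\omega$ is spanned by $\bdry_x$. Give it the contact form $dx+a(y)\,d\theta$, where $a'>0$, $a=y$ near $-\kappa$, and $a=y-c/R$ near $c/R$. This extends $\alpha$, is smooth along the core, and is positive on $\bdry_x$. So $W$ is a weak filling of its boundary.

The component of $\bdry W$ containing $Z$ is $Z(2)\#k(S^1\times S^2)$ for some $k\ge0$, since the collapsed fibers have slope $2$. Cap off the other components \cite{El2}. The tight contact structure splits along the connected sum \cite{Co}, so Weinstein 2--handles cancel the summands $S^1\times S^2$. We obtain a weak filling of $Z(2)$, which is a contradiction. \qed

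\medskip
\noindent\textbf{Remark.}\quad Some irreducible manifolds with $b_1>0$ and zero Thurston norm, such as $T^3$, are Stein fillable, and we have not determined which. We also make no claim that the structures in Theorem \ref{B} are universally tight.

\end{document}
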